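\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}
\def\A{\mathcal A}\def\I{\mathcal I}\def\D{\mathcal D}\def\LL{\mathcal L}
\def\Er{\mathcal E}\def\CC{\mathcal C}
\def\V{\mathsf V}\def\H{\mathsf H}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{The house of cards on a genome with random mutation probabilities:\\ a universal error threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We place Kingman's house-of-cards mutation at every locus of a long genome with $q$ alleles per locus and selection against unequal neighbours. The mutation probabilities of successive generations are i.i.d. Lines of descent then form a planar Potts model with layered disorder. For every $q$ and sufficiently strong disorder, we prove that the error threshold is continuous and that the mean order parameter vanishes with exponent $(3-\sqrt5)/2$. We also find the decay exponents at the threshold, in time and along the genome. None of them depends on $q$, although the transition with a constant mutation probability is discontinuous for $q>4$. This confirms, at strong disorder, the universality predicted by Senthil and Majumdar for Fisher's infinite-randomness exponents. The proof is a rigorous strong-disorder renormalisation of the random-cluster model. It applies to all real $q\ge1$, including Bernoulli percolation, and uses no exact solution.
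\end{abstract}

\section{Motivation and background}

Selection gathers a population near its fittest types, and mutation spreads it out again. The outcome can change abruptly with the mutation probability. In Kingman's one-locus model \cite{K78}, where a mutation erases the previous type, a condensate appears at the largest fitness value. In Eigen's sequence models \cite{E71} there is an error threshold, beyond which the population forgets its fittest sequence.

Yuan \cite{Y1} made the mutation probabilities in Kingman's model i.i.d., and obtained convergence to equilibrium and a criterion for condensation. The sequel \cite{Y2} compares the random and deterministic models and asks how far the effects of randomness carry over to richer models of mutation and selection. We study the effect of the same randomness on a genome of interacting loci. There it changes the nature of the threshold, and the new critical behaviour is the same for any number of alleles.

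Sequence models are spin systems in which one direction is time \cite{L87,T92,BBW97}. The present population is a boundary layer and its ancestors are the bulk; see \cite{HRWB02} for the role of ancestors in mutation--selection theory. With i.i.d.\ mutation probabilities the couplings are random from one layer to the next. For two alleles this is the Ising model of McCoy and Wu \cite{MW68}. Using the decimation scheme of Ma, Dasgupta and Hu \cite{MDH79}, Fisher \cite{F92,F95} predicted that its mean magnetisation has exponent $(3-\sqrt5)/2$. Senthil and Majumdar \cite{SM96} predicted the same exponents for all $q$-state Potts models, including those whose pure transition is of first order. Juh\'asz and Igl\'oi \cite{JI02} predicted them for percolation.

The Ising case is special because it can be expressed through free fermions; see \cite{CGG19,CHM} for rigorous work of this kind. For other $q$, the closest results known to us concern the existence of the two phases \cite{CK91,AKN93} and the rounding of first-order transitions by disorder \cite{AW90,GAL09}. They do not identify a critical exponent. The number $(3-\sqrt5)/2$ is also a persistence exponent of Brownian landscapes, found in \cite{LMF99} and proved by Cheliotis \cite{C05}. What has been missing is a proof that a model with no exact solution is governed by such a landscape at all scales. This paper gives one.

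\section{Models}

\subsection{The genome model with time-varying mutation probabilities}

Fix an integer $q\ge2$ and $s\in(0,1)$. A genome $g$ carries an allele $g_x\in\{1,\dots,q\}$ at each locus $x\in\{-\Lambda,\dots,\Lambda\}$. Its fitness is
\[F(g)=s^{\#\{x:\,g_x\ne g_{x+1}\}}.\]
The population is haploid and infinite. In generation $y$, selection is followed by mutation: each locus independently, with probability $\beta_y\in(0,1)$, receives a new allele drawn uniformly. The distribution of genomes thus obeys
\[P_y(g)=\sum_{g'}\frac{F(g')P_{y-1}(g')}{\sum_{g''}F(g'')P_{y-1}(g'')}\,Q_{\beta_y}(g',g),\qquad
Q_b(g',g)=\prod_x\Big((1-b)\mathbf 1_{\{g_x=g'_x\}}+\frac bq\Big).\]
Start in generation $-n$ with allele $1$ at every locus, and sample an individual in generation $n'\ge0$. Its line of descent $(g^y)_{-n\le y\le n'}$ has probability proportional to
\begin{equation}\label{line}
\prod_{y=-n+1}^{n'}F(g^{y-1})\,Q_{\beta_y}(g^{y-1},g^y).
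\end{equation}
If an event has probability $p$ under this law, call $(qp-1)/(q-1)$ its \emph{excess}. We always let $\Lambda\to\infty$ first, and define three quantities.
\begin{itemize}
\item The \emph{population overlap} $\I$ is the excess of $\{g^0_0=1\}$ for $n'=0$, in the limit $n\to\infty$. It plays the role of the condensate size.
\item The \emph{ancestral overlap} $\A_n$ is the excess of $\{g^0_0=1\}$ in the limit $n'\to\infty$, and $\A=\lim_n\A_n$.
\item The \emph{association} $\D(x)$ is the excess of $\{g^0_0=g^0_x\}$ as $n'\to\infty$ and then $n\to\infty$.
\end{itemize}
All these limits are monotone, and $0\le\I\le\A$; see Section \ref{s:rc}.

\subsection{The error threshold with a constant mutation probability}

If $\beta_y=b$ for all $y$, then \eqref{line} is an anisotropic Potts model. The threshold is the self-dual point $1-b=s$. The transition is continuous for $q\le4$ and discontinuous for $q>4$ \cite{DGHMT,DLM18}. For $q=2$, $\A$ vanishes with the Onsager--Yang exponent $1/8$. These facts are not used below.

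\subsection{The genome model with random mutation probabilities}

Write $1-\beta_y=s^{\xi_y}$. A generation is favourable if $\xi_y<1$, that is, if $\beta_y$ lies below the deterministic threshold. Let $\LL_1$ and $\LL_0$ be laws with bounded densities and compact supports in $(0,1)$ and $(1,\infty)$ respectively. We take $(\xi_y)_{y\in\Z}$ i.i.d.\ with law
\[\rho\LL_1+(1-\rho)\LL_0,\qquad\rho\in[0,1].\]
The control parameter $\rho$ is the frequency of favourable generations. We write $\P$ and $\E$ for the law of the environment. Let $\rho_0\in(0,1)$ be the value at which $\E[\ln((1-\beta_0)/s)]=0$. It does not depend on $s$.

\section{Main results}

\subsection{The error threshold}

\begin{theorem}[Threshold]\label{t1}
For every $q,\LL_0,\LL_1$ there is $s_0>0$ with the following property. For each $s<s_0$ there is $\rho_c\in(0,1)$ such that
\begin{enumerate}
\item if $\rho\le\rho_c$, then $\I=\A=0$ almost surely;
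\item if $\rho>\rho_c$, then $\A\ge\I>0$ almost surely.
\end{enumerate}
Moreover $\rho_c\to\rho_0$ as $s\to0$.
\end{theorem}

The equation defining $\rho_0$ has the same form as the condensation criterion in Example 1 of \cite{Y1}.

\subsection{Critical exponents}

\begin{theorem}[Universal exponents]\label{t2}
Let $s<s_0$ and $\lambda=(3-\sqrt5)/2$. Then
\[\E[\A]=(\rho-\rho_c)^{\lambda+o(1)}\qquad\text{as }\rho\downarrow\rho_c.\]
At $\rho=\rho_c$, as $n\to\infty$ and $x\to\infty$,
\[\E[\A_n]=n^{-\lambda/2+o(1)},\qquad \E[\D(x)]=(\ln x)^{-\lambda+o(1)}.\]
\end{theorem}

\begin{remark}
The quantities $\I,\A_n,\D(x)$ are connection probabilities in a random-cluster model. Both theorems hold for this model with any real $q\ge1$. For $q=1$ they concern Bernoulli percolation on $\Z^2$ in a layered random environment.
\end{remark}

\begin{remark}
The condition $s<s_0$ makes $\ln((1-\beta_y)/s)$ widely spread, so it is a strong-disorder condition. It serves to start an induction over scales. The same exponents are predicted at weak disorder, which we do not treat. We also do not determine the exponent of $\E[\I]$.
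\end{remark}

Here is the picture behind the theorems. Consider the random walk with steps $\ln((1-\beta_y)/s)$. A period in which it rises by $u$ sustains runs of one allele over about $e^u$ loci. A period in which it falls by $d$ transmits an allele about once in $e^d$ loci. So the run containing the origin can pass a fall that is smaller than the rise it has already collected. It survives up to height $\Gamma$ with probability about $\Gamma^{-\lambda}$, and a drift $\rho-\rho_c$ takes over at height $1/(\rho-\rho_c)$.

The obstacle is that these rules have errors of order one per generation. Over $n$ generations the errors would swamp the fluctuations $\sqrt n$ of the walk. We show that a long rise or fall has a \emph{true} height, whose uncertainty comes essentially from its two ends. Replacing heights by true heights at each scale stops the errors from accumulating.

Sections \ref{s:rc} and \ref{s:pieces} fix notation. Sections \ref{s:glue} and \ref{s:cal} contain the two deterministic lemmas. Sections \ref{s:ren} and \ref{s:crit} carry out the induction and construct $\rho_c$. Section \ref{s:gold} computes $\lambda$. Sections \ref{s:up} and \ref{s:low} give upper and lower bounds, and Section \ref{s:end} concludes.

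\section{Proofs}

Constants $c,C>0$ may change from line to line. Unless stated otherwise they depend only on $q,\LL_0,\LL_1$. We ignore integer parts of horizontal lengths, and shifts by $1/2$ under duality.

\subsection{The random-cluster representation}\label{s:rc}

We refer to \cite{G06} for the facts in this subsection. The measure \eqref{line} is a Potts model on points $(x,y)$. In its random-cluster representation a horizontal edge has parameter $1-s$, and an edge between rows $y-1$ and $y$ has parameter $q(1-\beta_y)/(q(1-\beta_y)+\beta_y)$. Row $-n$ is wired and the other boundaries are free. The excess of $\{g^0_0=1\}$ is the probability that the origin is connected to the wired row. The excess of $\{g^0_0=g^0_x\}$ is the probability that the two points are connected, possibly through that row. For real $q\ge1$ we take these as definitions.

The measures satisfy the FKG inequality and the domain Markov property. They increase stochastically when edges are added, vertices are wired together, or edge parameters are raised. This gives the monotone limits above, the inequality $\I\le\A$, and monotonicity in $\rho$. Given all other edges,
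\begin{equation}\label{fe}
\begin{gathered}
\text{a horizontal edge is closed with probability in }[s,qs],\\
\text{a vertical edge is open with probability in }[1-\beta_y,\,q(1-\beta_y)].
\end{gathered}
\end{equation}
The dual configuration is a random-cluster configuration with the same $q$.

Let $\phi_B$ be the free measure on a finite edge set $B$, and $\phi^0$ the free measure on $\Z^2$. A lower bound for $\phi_B$ of an increasing event remains valid under any conditioning outside $B$. In particular, trials in edge-disjoint boxes succeed at least as often as independent trials. We use this constantly, also for the dual.

\subsection{Pieces and chains}\label{s:pieces}

Layer $2y$ consists of the horizontal edges of row $y$, and layer $2y-1$ of the edges between rows $y-1$ and $y$. A \emph{strip} is a finite interval of layers. It is a \emph{ridge} if its first and last layers are even, and a \emph{gap} if they are odd. Duality exchanges ridges and gaps. For an interval $W$ and a strip $I$, let $\V(W,I)$ and $\H(W,I)$ be the events that the box $W\times I$ has an open vertical, respectively horizontal, crossing. Paths never use the wiring.

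At \emph{scale} $\tau$, we say that a strip $I$ has \emph{depth} $d$, \emph{lifetime} $u$, or \emph{toll} $\alpha$ if, respectively,
\begin{align}
\phi_{[0,t]\times I}\big(\V([0,t],I)\big)&\ge1-\exp(-te^{-d})&&\text{for all }t\ge e^\tau,\tag{V}\\
\phi_{[-t,2t]\times I}\big(\H([0,t],I)\big)&\ge1-te^{-u}&&\text{for all }t\ge e^\tau,\tag{H}\\
\sum_{|x|\le t}\phi_{[-10t,10t]\times I}\big((0,\text{bottom})\leftrightarrow(x,\text{top})\big)&\ge te^{-\alpha}&&\text{for }t=e^\tau.\tag{T}
\end{align}
These are one-sided bounds. By repeated trials, if a box of length $t$ is crossed vertically with free probability at least $p$, then $I$ has depth $\ln(2t/p)$ at scale $\ln t$. If $I$ has toll $\alpha$, then any given vertex on either side is joined to the opposite side, within horizontal distance $11e^\tau$, with probability at least $e^{-\alpha}/3$. So $I$ then has depth $\tau+\alpha+C$ at scale $\tau+C$.

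\begin{definition}
An \emph{up piece} of level $\Gamma$, height $h\ge\Gamma$ and error $\eta\ge1$ is a ridge which, at scale $\Gamma$, has lifetime $h-\eta$ and toll $\eta$, and whose dual has depth $h+\eta$. A \emph{down piece} is a gap whose dual is an up piece.
\end{definition}

The level $\Gamma$ is always large. A \emph{chain} is a union of $N$ consecutive pieces of the same level, alternately up and down. Its \emph{profile} is $f_0=0$, $f_i=f_{i-1}\pm h_i$, with the plus sign for up pieces. Put
\[U=\max_{i\le j}(f_j-f_i),\qquad D=\max_{i\le j}(f_i-f_j),\]
\[L=10\ln\Big(N+\sum_ih_i\Big),\qquad\Er=C_0\Big(\sum_i\eta_i+N^2L\Big),\]
where $C_0$ is a large constant. The chain is \emph{ascending} if $f_0\le f_i\le f_N$ for all $i$, and \emph{descending} if the reverse inequalities hold.

\subsection{Gluing pieces}\label{s:glue}

The first lemma is the decimation scheme of \cite{MDH79,F92} with explicit errors.

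\begin{lemma}\label{glue}
Let $I$ be a chain of level $\Gamma$ and let $\tau\ge\Gamma+L$. The following hold at scale $\tau$.
\begin{enumerate}
\item[(a)] If $I$ begins and ends with up pieces, it has lifetime $f_N-\Er$.
\item[(b)] If $I$ is ascending and $D\le\tau$, it has toll $\Er+(\tau-f_N)_+$.
\item[(c)] If $I$ is ascending, $h_1,h_N\ge\Gamma+2\Er$, $2\Er\le f_i\le f_N-2\Er$ for $0<i<N$, and $D+2\Er\le\tau\le f_N-2\Er$, then it has toll $C(\eta_1+\eta_N+NL)$.
\item[(d)] If $I$ is descending and $U\le\tau$, it has depth $|f_N|+\Er$.
\end{enumerate}
Only the lifetimes and tolls of the up pieces and the depths of the down pieces are used.
\end{lemma}

\begin{proof}
Put $M=2NL$ and $T=e^\Gamma$. We maintain a list of disjoint ridges $K_1,\dots,K_r\subset I$, called \emph{cores}, and numbers $u_1,\dots,u_r,d_0,\dots,d_r$. At the current scale $\theta$ they have these properties.
\begin{itemize}
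\item $K_i$ has lifetime $u_i+2M$.
\item For $0<i<r$, the strip from the bottom of $K_i$ to the top of $K_{i+1}$, called a \emph{link}, has depth $d_i$.
\item In case (d), the strip from the bottom of $I$ to the top of $K_1$ has depth $d_0$; if $r=0$, this strip is $I$. In the other cases, any given vertex on the bottom of $I$ is joined to the top of $K_1$ within distance $e^\theta$, with probability at least $e^{-d_0}$. The same holds at the other end with $d_r$.
\end{itemize}
We also maintain the following comparison with the profile.
\begin{quote}
$(*)$ The rise of $f$ along $K_i$ is at least $u_i+2M$. The fall of $f$ between consecutive cores, or between an end of $I$ and the nearest core, is at most the corresponding $d_i$. The differences between the $u_i,d_i$ and these increments add up to at most $\Er/2$.
\end{quote}

\emph{The initial list.} Call an up piece \emph{strong} if $h-\eta-2M\ge\Gamma+L$, and \emph{weak} otherwise. The strong pieces are the first cores, with $u=h-\eta-2M$.

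Let $z$ be a vertex on the bottom of an up piece with error $\eta$, followed by a down piece $J$ with height $h'$ and error $\eta'$. Shift the box $[0,T]\times J$ by an independent amount, uniform in $[z-2T,z+T]$, and choose a vertical crossing of it if there is one. Each vertex within horizontal distance $T$ of $z$ is the starting point of this crossing with probability at least $ce^{-h'-\eta'}$. By (T), $z$ is joined to the top of $J$, within distance $CT$, with probability at least $ce^{\Gamma-h'-\eta-\eta'}$.

To pass from one core to the next, cross the first down piece in $[0,T]$, repeat this move for each weak piece, and join the two end points to the far sides of the cores. All this takes place within distance $CNT\le e^{\Gamma+L}$. So at scale $\Gamma+L$ we may take for $d_i$ the sum of the heights of the down pieces involved, minus $\Gamma$ for each weak piece, plus $C(\eta+L)$ for each piece involved. The ends are treated in the same way. A weak piece has $0\le h-\Gamma\le\eta+3M$. Hence $(*)$ holds, with total difference at most $C(\sum\eta_i+NM)$.

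Suppose that there is no core in case (a) or (b). Then $f_N\le\Gamma+\Er/2$, so (a) is trivial. In (b) we have $f_N\ge\Gamma$, so the sum of $h-\Gamma$ over the down pieces is at most that over the up pieces. The moves above, followed by (T) in the last piece, show that the sum in (T) is at least $e^{\Gamma-\Er/2}\ge e^{f_N-\Er}$. This proves (b) in that situation.

\emph{The steps.} At step $j\ge1$, let $v$ be the smallest of $u_1,\dots,u_r,d_1,\dots,d_{r-1}$. Stop if $v>\tau-M$. Also stop if $r=0$ in case (d), or $r=1$ in the other cases. Otherwise put $t=e^{v+jL}$ and do one of the two operations below; the new scale is $\theta=\ln t+L$. Each operation removes a core and does not decrease $v$. So $t$ is at least $e^\theta$ for the previous scale, and the new scale is at most $v+M\le\tau$. Every core is crossed horizontally over length $4t$ with probability at least $1/2$. In case (d), $(*)$ and the descending property give $d_0\ge u_1$ and $d_r\ge u_r$.

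\emph{Operation 1: $v=u_i$.} Require a horizontal crossing of $K_i$ over $[-t,t]$, and vertical crossings of both adjacent links in $[0,t]$. These paths meet. By FKG the probability is at least $ce^{2u_i-d_{i-1}-d_i}$. So we may delete $K_i$ and give the merged link depth $d_{i-1}+d_i-u_i+2M$. At an end, in cases (a)--(c), the same argument replaces $d_0$ by $d_0+d_1-u_1+C$.

\emph{Operation 2: $v=d_i$.} Let $K$ be the link, which contains $K_i$ and $K_{i+1}$. A box of length $t$ in $K$ fails to be crossed vertically with probability at most $\exp(-e^L)$. A box of length $2t$ fails to be crossed horizontally only if this fails in both cores, which has probability at most $4t^2e^{-u_i-u_{i+1}-4M}$. The first bound is smaller than the second, by the choice of $L$. Horizontal crossings over $[lt,(l+2)t]$ and vertical crossings in $[lt,(l+1)t]$, for consecutive $l$, form a long horizontal crossing. A union bound shows that $K$ is a core with $u=u_i+u_{i+1}-d_i$. Each neighbouring link is extended across $K$ by a horizontal crossing of the nearer old core and a vertical crossing of $K$. By FKG this raises its depth by at most $2M$. At an end, in cases (a)--(c), it raises $d_0$ or $d_r$ by at most $C$.

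There are at most $N$ steps, and each adds at most $CM$ to the total difference. So $(*)$ persists if $C_0$ is large.

\emph{Conclusion.} In (d), every core has $u_i\le U-2M\le\tau-M$. So we stop with $r=0$, and $(*)$ gives the claim.

In (a), take $t=e^\tau$. A horizontal crossing of any core suffices, and the remaining links have $d_i>\tau-M$. So the failure probability is at most
\[\prod_{i=1}^rte^{-u_i-2M}\le t\exp\Big(-\sum_{i=1}^r u_i+\sum_{0<i<r}d_i\Big)\le te^{-f_N+\Er}.\]
Since $\tau$ can be replaced by any larger number, this is (H).

In (b), suppose first that all $u_i>\tau-M$, and take $t=e^\tau$. Require the two end connections, horizontal crossings of all cores over $[-2t,2t]$, and vertical crossings of all links in $[0,t]$. By FKG, each term in (T) is at least
\[\exp\Big(-d_0-d_r-\sum_{0<i<r}(d_i-\tau)_+-CN\Big).\]
This is at least $e^{-\Er}$ by $(*)$, because $I$ is ascending and $D\le\tau$. Otherwise $r=1$. The same construction with $t=e^{u_1+M}$ then bounds the sum in (T) below by $ce^{u_1-d_0-d_1}\ge e^{f_N-\Er}$.

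In (c), the first and last pieces are strong. By $(*)$ and the margins, $u_1>d_1$ and $u_r>d_{r-1}$ whenever $r\ge2$. So an end core is never deleted, and $d_0+d_r\le C(\eta_1+\eta_N+NL)$. All links have depth at most $\tau-M$, so we stop with $r=1$ and $u_1\ge\tau$. The bound in (b) gives the claim.
\end{proof}

Taking $\tau=\max(D,\Gamma)+L$ in (b), we obtain that
\begin{equation}\label{vert}
\text{an ascending chain has depth }\max(D,\Gamma)+2\Er\text{ at scale }\max(D,\Gamma)+2\Er.
\end{equation}
The dual statements also hold. For example, let a chain begin and end with down pieces. Then, under any conditioning outside $[-t,2t]\times I$, the event $\V([0,t],I)$ has probability at most $te^{f_N+\Er}$, for $t\ge e^{\Gamma+L}$.

\subsection{The true height of a chain}\label{s:cal}

Lemma \ref{glue} adds up the errors of all the pieces. The next lemma replaces the sum by the maximum, at the price of changing the height.

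\begin{definition}
An ascending or descending chain is \emph{regular} for $(\Gamma',m)$ if $N\ge3$, $m\ge100N\Er$, all $h_i\ge\Gamma+m$, all $f_i$ with $0<i<N$ are at distance at least $m$ from $f_0$ and $f_N$, and
\[\min(U,D)\le\Gamma'-m,\qquad|f_N|\ge\Gamma'+m.\]
\end{definition}

\begin{lemma}\label{cal}
A regular chain is a piece of level $\Gamma'$ with a height $h'$ satisfying $\big|h'-|f_N|\big|\le m$, and with error at most $C(\max_i\eta_i+NL)$.
\end{lemma}

\begin{proof}
By duality, assume that the chain $I=J_1\cup\dots\cup J_N$ is descending. Put $\Delta=|f_N|$, $\eta=\max_i\eta_i$, $\Theta=e^{\Gamma'}$ and $T=e^{\Gamma+m/10}$. Call a probability \emph{tiny} if it is at most $\Theta^C\exp(-e^{\Er})$. Since $e^{\Er}\ge(\sum h_i)^{10}$, tiny terms are negligible in all comparisons below.

Work on the cylinder $(\Z/\Theta\Z)\times I$. For $a,b\in\{0,1\}$ let $\phi^{ab}$ be the measure with the bottom wired if $a=1$ and the top wired if $b=1$. All wired vertices are wired together. Let $p^{ab}$ be the probability of a vertical crossing. We define $h'$ by
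\[p^{00}=\Theta e^{-h'}.\]
Lemma \ref{glue}(d) gives $p^{00}\ge c\Theta e^{-\Delta-\Er}$. The main claim is
\begin{equation}\label{ratio}
p^{1b}\le Ce^{4\eta}p^{0b},\qquad b=0,1.
\end{equation}
Divide the circle into windows $W_i$ of length $T$. Let $X_i$ be the event that the bottom of $I$ in $W_i$ is connected to the top of $I$. Call $i$ and $i'$ \emph{far} if their distance exceeds $20$.

\emph{Step 1: crossings start from one place.} We show, for any of the measures $\phi^{ab}$, that
\begin{equation}\label{pairs}
\phi^{ab}(X_i)\le Te^{-\Delta+5N\Er},\qquad\sum_{i'\text{ far from }i}\phi^{ab}(X_i\cap X_{i'})\le Te^{-\Delta-m/2}.
\end{equation}
Take a stretch realising the largest rise of $f$. The part of the chain below it is descending. Take the largest rise in that part, and continue until only $J_1$ is left. This writes
\[I=G_0K_1G_1\cdots K_rG_r,\qquad G_0=J_1,\]
where the $K_j$ have rises $u_1\le\dots\le u_r$. The chain $I_j=G_0K_1\cdots G_j$ is descending, with largest rise $u_j$ for $j\ge1$. Let $d_j$ and $\Delta_j$ be the falls of $f$ along $G_j$ and $I_j$. Put $t_0=T$, $t_j=e^{u_j+3\Er}$ for $1\le j\le r$, and $t_{r+1}=\Theta$. Regularity gives $\ln t_{j+1}\le\Delta_j-m+3\Er$.

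By the dual of \eqref{vert}, except with tiny probability, every window of length $t_j$ contains a dual vertical crossing of $I_j$, for all $j\le r$. A path from $W_i$ then stays within distance $t_j$ of $W_i$ until it first reaches the top of $I_j$. So it crosses $G_j$ in the window of length $3t_j$ centred at $W_i$. By Lemma \ref{glue}(a), this has probability at most $3t_je^{-d_j+\Er}$, given everything outside a box of length $9t_j$ in $G_j$. These boxes are disjoint, and their product bound is the first inequality in \eqref{pairs}.

Suppose that the distance from $W_i$ to $W_{i'}$ lies between $10t_j$ and $10t_{j+1}$. The boxes $0,\dots,j$ of $i'$ are disjoint from those of $i$, which gives a further factor $Te^{-\Delta_j+5N\Er}$. There are at most $20t_{j+1}/T$ such $i'$. Summing over $j$ gives the second inequality. The first one and the lower bound on $p^{00}$ also show that $|h'-\Delta|\le m$.

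\emph{Step 2: removing the distant wiring.} Fix $i$, and let $S$ be the set of bottom vertices in windows not far from $i$. Let $\phi^S$ be the measure with $S$ wired, together with the top if $b=1$. Under $\phi^{1b}$, reveal the clusters of all bottom vertices outside $S$. The rest of the configuration is dominated by $\phi^S$. If $X_i$ holds and no far $X_{i'}$ does, then the crossing lies in the unrevealed part. Hence
\begin{equation}\label{st2}
\phi^{1b}(X_i)\le\phi^S(X_i)+Te^{-\Delta-m/2}.
\end{equation}

\emph{Step 3: removing the remaining wiring.} Let $B=(W_{i-100}\cup\dots\cup W_{i+100})\times(J_1\cup J_2)$. Let $Y$ be the event that the top of $I$ is connected to a vertex of $B$ by edges outside $B$. Let $Z$ be the event that $S$ is connected, inside $B\cap J_1$, to the top of $J_1$ or to a lateral side of $B$. Then $X_i\subset Y\cap Z$. Except with tiny probability, $J_1$ has dual vertical crossings in $W_{i\pm21}$. So, given the edges outside $B$, the lifetime of the dual of $J_1$ bounds the probability of $Z$ by
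\[CTe^{-h_1+\eta}\le1/2.\]
On $Z^c$, reveal the clusters of $S$. They and their boundary edges lie in $B$, and the rest is dominated by $\phi^{0b}$. Thus $\phi^S(Y)\le2\phi^S(Y\cap Z^c)\le2\phi^{0b}(Y)$, and
\begin{equation}\label{st3}
\phi^S(X_i)\le CTe^{-h_1+\eta}\phi^{0b}(Y).
\end{equation}

\emph{Step 4: rebuilding a crossing.} Work under $\phi^{0b}$. Except with tiny probability, $J_2$ has open vertical crossings in $W_{i\pm102}$, and $J_1$ has dual vertical crossings in $W_{i\pm101}$. Let $\gamma_-$ and $\gamma_+$ be the outermost of these open crossings, and let $\Omega$ be the set of edges of $J_2$ strictly between them. The paths $\gamma_\pm$ are determined without looking at $\Omega$.

A path realising $Y$ must meet the closed region between $\gamma_-$ and $\gamma_+$, since the dual crossings stop it from arriving through $J_1$. So the top of $I$ is joined to a vertex $x$ of this region, on the top or bottom row of $J_2$, by edges outside $\Omega\cup(W_i\times J_1)$. Condition on all edges outside this set.

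With probability at least $cTe^{-h_1-\eta}$, the box $W_i\times J_1$ has a vertical crossing. Reveal the box, and let $z$ be the end point of a crossing. In the free box $B'=(W_{i-1000}\cup\dots\cup W_{i+1000})\times J_2$, the vertices $x$ and $z$ are connected with probability at least $ce^{-2\eta}$. This follows by FKG from the toll of $J_2$, used twice, and its lifetime. The bound persists if all edges of $B'\setminus\Omega$ are conditioned to be open. That conditioning wires each of $\gamma_-$ and $\gamma_+$, so the resulting law on $\Omega$ is dominated by our conditional law. Therefore, up to a tiny term,
\begin{equation}\label{st4}
\phi^{0b}(X_i)\ge cTe^{-h_1-3\eta}\phi^{0b}(Y).
\end{equation}

Combine \eqref{st2}--\eqref{st4} and sum over $i$. If more than $41$ of the $X_i$ occur, each of them has a far partner. So \eqref{pairs} gives $\sum_i\phi^{0b}(X_i)\le41p^{0b}+\Theta e^{-\Delta-m/2}\le Cp^{0b}$. This proves \eqref{ratio}. Applying it also with top and bottom exchanged, we get $p^{11}\le Ce^{8\eta}p^{00}$.

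\emph{Step 5: return to boxes.} Under any boundary condition, a window of length $\Theta/100$ contains a dual vertical crossing of $I$, except with tiny probability. To bound the probability of an open crossing starting in such a window, reveal the outermost dual crossings in the two adjacent windows.

Under $\phi^{00}$, the law between them is dominated by the free measure on a box of length $\Theta$. So that box is crossed with probability at least $cp^{00}$, and $I$ has depth $h'+C$ at scale $\Gamma'$. Under any boundary condition, the law between them is dominated by $\phi^{11}$. So $\V([0,t],I)$ has probability at most $C(t/\Theta)p^{11}$ for $t\ge\Theta$, and the dual of $I$ has lifetime $h'-8\eta-C$. Finally, Lemma \ref{glue}(c) gives the toll of the dual.
\end{proof}

\subsection{The renormalisation}\label{s:ren}

The pieces of generation $0$ are the single layers. An even layer is an up piece of height $\ln(1/s)$. Layer $2y-1$ is a down piece of height $\xi_y\ln(1/s)$. Let $\Gamma_0$ be half the smallest possible height. By \eqref{fe}, these are pieces of level $\Gamma_0$ with error at most $C$. We make $\Gamma_0$ large by taking $s$ small. Put
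\[R_k=e^{\sqrt{\ln\Gamma_k}},\quad\Gamma_{k+1}=R_k\Gamma_k,\quad m_k=\Gamma_k^{2/3},\quad\kappa_k=\Gamma_k\ln^3\Gamma_k,\quad n_k=R_k^2\ln^2\Gamma_k.\]
Then $k\le3\sqrt{\ln\Gamma_k}$. So $R_k^C$, $C^k$ and $\prod_{j\le k}\ln^C\Gamma_j$ are all $\Gamma_k^{o(1)}$, where $o(1)\to0$ as $\Gamma_k\to\infty$, uniformly in $s$. We call pieces of level $\Gamma_k$ \emph{$k$-pieces}. When $k$ is fixed we drop the index and write $\Gamma'=\Gamma_{k+1}$. A probability is \emph{negligible} if it is smaller than any power of $\Gamma^{-1}$.

Suppose that the layers have been divided into $k$-pieces, with two-sided profile $f$. A vertex $v$ is a \emph{$\Gamma'$-minimum} if there are $a<v<b$ with $f_a,f_b\ge f_v+\Gamma'$, with $f\ge f_v$ on $[a,v]$, and with $f>f_v$ on $(v,b]$. Define $\Gamma'$-maxima by changing the sign of $f$. Minima and maxima alternate. The chains between them are the \emph{slopes}. An up slope is characterised by $f_0<f_i\le f_N$ for $i>0$, $f_N\ge\Gamma'$ and $D<\Gamma'$; a down slope is its mirror image.

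The slopes are the $(k+1)$-pieces. If a slope is regular for $(\Gamma',m)$, it receives the height of Lemma \ref{cal}. Otherwise it receives the height $|f_N|$. Its error $\eta'$ is the smallest valid one. If the slope is irregular and $\Gamma'\ge\Gamma+L$, then $\eta'\le\Er$ by Lemma \ref{glue}. In all cases, opening a straight primal or dual line shows that
\begin{equation}\label{triv}
\eta'\le C(|f_N|+\Gamma_0\ell),
\end{equation}
where $\ell$ is the number of layers. This construction does not depend on $\rho$.

We regard a piece as a word, made of its layers, their values of $\xi$, and its division into pieces of lower levels. Let $\zeta$ be the number of favourable generations in it, minus $\rho$ times the number of all its generations. Let $\CC_k$ be the $k$-piece containing layer $0$, with that layer marked. The induction hypothesis $(\mathrm I_k)$ has five parts. Superscripts $\pm$ refer to independent up and down pieces, and we write $X=h^+-h^-$ and $\bar\ell_k=\E\ell^++\E\ell^-$.
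\begin{enumerate}
\item[(i)] The $k$-pieces form a stationary alternating renewal sequence of independent words, with laws $\nu_k^\pm$. Thus $\CC_k$ is biased by its number of even layers, and given $\CC_k$ the other pieces are independent with laws $\nu_k^\pm$.
\item[(ii)] $c\le\operatorname{Var}(X)/\Gamma_k^2\le C$ and $\E e^{ch^\pm/\Gamma_k}\le2$. For $k\ge1$, the events $\{h^\pm\le3\Gamma_k/2\}$ and $\{h^\pm\ge2\Gamma_k\}$ have probability at least $1/4$.
\item[(iii)] $\P(h^\pm\in[x,x+y])\le A_ky/\Gamma_k$ for all $x$ and all $y\ge m_k$, where $A_k=C\prod_{j<k}\ln^{10}\Gamma_j$. For $k=0$ this is required only of $h^-$.
\item[(iv)] $\|\eta^\pm\|_8\le\Gamma_k^{1/3}$.
\item[(v)] $\bar\ell_k\ge C^{-k}(\Gamma_k/\Gamma_0)^2$, $\|\ell^\pm\|_r\le(Cr)^k(\Gamma_k/\Gamma_0)^2$ for $r\ge1$, and $\|\zeta^\pm\|_2\le C^k\Gamma_k/\Gamma_0$.
\end{enumerate}
The hypothesis $(\mathrm I_0)$ holds for $\rho$ in a fixed neighbourhood of $\rho_0$. We also use the condition of small drift
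\begin{equation}
|\E X|\le\Gamma_kR_k^{-2}.\tag{$\mathrm D_k$}
\end{equation}

We need the strong approximation of Koml\'os, Major and Tusn\'ady \cite{KMT}, with the uniform constants of Sakhanenko \cite{S84}. Let $S_j$ be sums of i.i.d.\ centred variables with variance $v\ge c_1$ and $\E e^{c_2|S_1|}\le4$. They can be coupled with a standard Brownian motion $B$ so that
\[\P\Big(\max_{j\le n}|S_j-B(vj)|>C\ln n+x\Big)\le Ce^{-x/C},\qquad C=C(c_1,c_2).\]
Under $(\mathrm I_k)$ and $(\mathrm D_k)$ this has the following consequence.
\begin{quote}
(W) Except with negligible probability, $n$ consecutive independent pieces all have height at most $\kappa$, and their profile stays within $\kappa$ of a driftless Brownian motion with variance $\operatorname{Var}(X)$ per pair of pieces.
\end{quote}

\begin{proposition}\label{step}
If $s$ is small enough, then $(\mathrm I_k)$ and $(\mathrm D_k)$ imply $(\mathrm I_{k+1})$, for every $k$.
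\end{proposition}

\begin{proof}
(i). This is the renewal property of Neveu and Pitman \cite{NP89}. Place a string of alternating slopes at a given position. Its members are consecutive slopes of the whole sequence if and only if the pieces before and after it satisfy conditions that depend only on the types of the first and last member. For example, going backwards from an up slope, the profile must rise by $\Gamma'$ before going below its starting value. So the law of the string factorises. Slopes are therefore independent, and $\nu_{k+1}^\pm$ is the product weight restricted to slopes and normalised.

The same factorisation realises $\nu_{k+1}^+$ in a one-sided sequence. Wait for the first rise of $\Gamma'$, and then for the first subsequent fall of $\Gamma'$, at time $\sigma$. The chain from the last minimum before the rise to the last maximum before the fall has this law. Down slopes are realised in the same way.

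(ii). By (W), each block of $R^2$ pairs contains such a rise and fall with probability at least $c$. So $\P(\sigma>xR^2)\le Ce^{-cx}$. By Bernstein's inequality, the profile oscillates by more than $x\Gamma'$ in $xR^2$ steps with probability at most $Ce^{-cx}$. Once $\Gamma_0$ is large, these constants depend only on the variance bounds in (ii). This gives a uniform exponential moment for $|f_N|/\Gamma'$.

By (W), as $\Gamma\to\infty$ the law of $|f_N|/\Gamma'$ tends to that of the height of a Brownian slope at threshold $1$. This is $1$ plus a standard exponential variable \cite{NP89}. The change from $|f_N|$ to $h'$ is at most $m$. So $\operatorname{Var}(X)/\Gamma'^2$ is close to $2$ at the new level, and (ii) holds with the same constants. We also obtain $cR^2\le\E N\le CR^2$.

(iii). Consider up slopes; down slopes are symmetric. Let $Z_j$ be the height of the $j$th peak above the running minimum. Take $m\le y\le\Gamma$ and $x\ge\Gamma'-y$. If $f_N\in[x,x+y]$, then some $Z_j$ lies in $[x,x+y]$, no earlier one exceeds $x+y$, and afterwards the profile falls by $\Gamma'$ before exceeding that peak. The last event has conditional probability at most $C\kappa/\Gamma'$, by (W).

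Up to a negligible event, $Z_{j-1}\ge x-\kappa$ and $Z_j-Z_{j-1}$ is a fresh copy of $X$. Given the past, this lands in the interval with probability at most $A_ky/\Gamma$. From any value at least $x-\kappa$, the sequence $Z$ exceeds $x+y$ within $\ln^6\Gamma$ steps with probability at least $c$. So the expected number of eligible $j$ is at most $C\ln^6\Gamma$. Altogether,
\[\P(f_N\in[x,x+y])\le CA_k(\ln^9\Gamma)\,y/\Gamma'.\]
Larger $y$ follow by subdivision. The shift by at most $m_k\le m_{k+1}$ costs a factor $3$.

(iv). Discard the negligible event that $\sigma>n$ or one of the first $n$ heights exceeds $\kappa$. Its contribution is controlled by \eqref{triv} and (v). Call a pair $i<j$ a \emph{tie} if $|f_j-f_i|$ is within $m$ of $0$, $\Gamma$ or $\Gamma'$. By (iii), a tie occurs among $n$ pieces with probability at most
\begin{equation}\label{tie}
Cn^2A_km/\Gamma=\Gamma^{-1/3+o(1)}.
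\end{equation}
For $k=0$, note that a single up piece never makes a tie. By (iv) at level $k$, $100N\Er\le m$ except with probability $\Gamma^{-8/3+o(1)}$. So the slope is irregular with probability at most $\Gamma^{-1/3+o(1)}$.

Let $\eta_{(1)}\ge\eta_{(2)}$ be the two largest of the $n$ errors. Lemmas \ref{glue} and \ref{cal} give
\[\eta'\le C\eta_{(1)}+Cn\,\eta_{(2)}\mathbf 1_{\{\text{irregular}\}}+\Gamma^{o(1)}.\]
We have $\|\eta_{(1)}\|_8\le n^{1/8}\Gamma^{1/3}$. Also $\P(\eta_{(2)}>x\Gamma^{1/3})\le n^2x^{-16}$, so $\|\eta_{(2)}\|_{12}\le\Gamma^{1/3+o(1)}$. By H\"older's inequality, the middle term has $L^8$ norm at most $\Gamma^{1/3-1/72+o(1)}$. Hence
\[\|\eta'\|_8\le C(R\ln\Gamma)^{1/4}\Gamma^{1/3}\le(R\Gamma)^{1/3}.\]

(v). The ergodic theorem and $\E N\ge cR^2$ give $\bar\ell_{k+1}\ge cR^2\bar\ell_k$. The event $\{\sigma\ge i\}$ is independent of the $i$th piece, so Minkowski's inequality gives $\|\ell'\|_r\le CrR^2\max_\pm\|\ell^\pm\|_r$. By the law of large numbers, $\E\zeta^++\E\zeta^-=0$. Doob's inequality for the stopped sums over pairs then gives $\|\zeta'\|_2\le C(\E\sigma)^{1/2}\max_\pm\|\zeta^\pm\|_2$.
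\end{proof}

Call $\CC_k$ \emph{normal} if its height is at most $\kappa_k$ and its error is at most $\Gamma_k^{1/2}$. By (i), (ii), (iv), (v) and the Cauchy--Schwarz inequality,
\begin{equation}\label{normal}
\P(\CC_k\text{ is not normal})\le\Gamma_k^{-1/2},\qquad\P(\ell(\CC_k)>\Gamma_k^{2+\gamma})\le\Gamma_k^{-1}.
\end{equation}
The second bound holds for each fixed $\gamma>0$ and large $k$.

\subsection{The critical value}\label{s:crit}

\begin{proposition}\label{crit}
For small $s$ there is $\rho_c=\rho_c(s)$, tending to $\rho_0$ as $s\to0$, with the following property. Fix $s$ and $\gamma>0$. If $k$ is large and $|\rho-\rho_c|\le\Gamma_k^{-1-\gamma}$, then $(\mathrm I_j)$ and $(\mathrm D_j)$ hold for all $j\le k$. If also $\rho-\rho_c\ge\Gamma_k^{-5/4}$, then at level $k$
\[\E X=(\rho-\rho_c)\Gamma_k^{2+o(1)}.\]
\end{proposition}

\begin{proof}
Let $\mu_k(\rho)=\E X/\bar\ell_k$ be the drift per layer at level $k$. Then $\mu_0=a\Gamma_0(\rho-\rho_0)$ for a constant $a>0$. Let $\chi=h'-|f_N|$ be the correction to the height of a slope, so that $|\chi|\le m_k$. By the ergodic theorem,
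\[\mu_{k+1}-\mu_k=(\E\chi^+-\E\chi^-)/\bar\ell_{k+1}.\]
The law $\nu_{k+1}^\pm$ has density proportional to $\rho^{l_1}(1-\rho)^{l_0}$ with respect to a measure that does not depend on $\rho$. Here $l_1$ and $l_0$ count the favourable and unfavourable generations. For a function $G$ of the word, the derivative of $\E G$ in $\rho$ is therefore $\operatorname{Cov}(G,\zeta)/(\rho(1-\rho))$. To avoid questions of differentiability, apply this conditionally on $\ell\le\ell_0$, and let $\ell_0\to\infty$ in the resulting Lipschitz bound. Taking $G=\chi$ and $G=\ell$ and using (v), we find on any interval where $(\mathrm I_{k+1})$ holds that
\begin{equation}\label{mu}
|\mu_{k+1}-\mu_k|\le\Gamma_0^2\Gamma_k^{-4/3+o(1)},\qquad\operatorname{Lip}(\mu_{k+1}-\mu_k)\le\Gamma_0\Gamma_k^{-1/3+o(1)}.
\end{equation}

Put $\delta_k=\Gamma_0\Gamma_k^{-1}\exp(-\ln^{2/3}\Gamma_k)$. Suppose that $\mu_k$ has a zero $\rho_k$. Suppose also that, on $[\rho_k-\delta_k,\rho_k+\delta_k]$, $(\mathrm I_k)$ holds and the difference quotients of $\mu_k$ lie in $[a\Gamma_0/2,2a\Gamma_0]$. By (v), $(\mathrm D_k)$ holds on this interval, and hence so does $(\mathrm I_{k+1})$.

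The Lipschitz constants in \eqref{mu} have sum $o(\Gamma_0)$, so the bounds on the difference quotients persist. Also $\mu_{k+1}$ has a zero $\rho_{k+1}$ with $|\rho_{k+1}-\rho_k|\le\Gamma_0\Gamma_k^{-4/3+o(1)}$, which is much smaller than $\delta_k$. So the intervals are nested and the induction continues. Let $\rho_c=\lim\rho_k$. Then $|\rho_c-\rho_k|\le\Gamma_0\Gamma_k^{-4/3+o(1)}$, and all the claims follow.
\end{proof}

From now on $s$ is fixed, and constants may depend on it.

\subsection{The golden mean}\label{s:gold}

Start from an ascending chain $I_0$, with end vertices $c_0<d_0$ and rise $w$. The \emph{growth} of $I_0$ repeats the following move. Let $[c,d]$ be the current chain. Extend it to the first vertex after $d$ that is higher than $f_d$, provided that no vertex lower than $f_c$ comes first. If this is impossible, extend it backwards to the first vertex lower than $f_c$, provided that no vertex higher than $f_d$ comes first. If both are impossible, the growth is \emph{blocked}.

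Put $\mathsf R(t)=f_{d_0+t}-f_{d_0}$ and $\mathsf L(t)=f_{c_0}-f_{c_0-t}$, and let bars denote running maxima. Call $(a,b)$ a \emph{blocking pair} if
\begin{equation}\label{pair}
w+\mathsf L(a)+\bar{\mathsf R}(b)<0,\qquad w+\mathsf R(b)+\bar{\mathsf L}(a)<0.
\end{equation}
The growth cannot pass a blocking pair, and a blocked growth exhibits one. The rise available up to $(a,b)$ is $w+\bar{\mathsf L}(a)+\bar{\mathsf R}(b)$.

The exponent in the next lemma is the one of \cite{F95,LMF99,C05}. We give a short proof in the form that we need.

\begin{lemma}\label{bm}
Let $\mathsf L,\mathsf R$ be independent Brownian motions and $0<w\le W$. The probability that no blocking pair has $w+\bar{\mathsf L}(a)+\bar{\mathsf R}(b)<W$ lies between $(w/W)^\lambda$ and $2(w/W)^\lambda$.
\end{lemma}

\begin{proof}
Give each motion its own clock, and put
\[x=w+\mathsf L+\bar{\mathsf R},\qquad y=w+\mathsf R+\bar{\mathsf L},\qquad r=w+\bar{\mathsf L}+\bar{\mathsf R}.\]
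Run $\mathsf R$ until $y=0$, then $\mathsf L$ until $x=0$, and so on. Stop when $r=W$ or $x=y=0$. A turn that starts from the value $z$ increases $r$ with probability $z/r$, and the increase is the starting value of the next turn. So there are almost surely finitely many turns. Up to a null set, the event in the lemma is that $r$ reaches $W$. Consider
\[\Phi=r^{\lambda-1}(x+y)-\lambda r^{\lambda-2}xy.\]
It is affine in $y$. While $\mathsf R$ runs, $r$ and $x$ increase together, and only when $y=r$. At such points
\[(\partial_r+\partial_x)\Phi=-(\lambda^2-3\lambda+1)\,xr^{\lambda-2}=0.\]
The same holds with the roles exchanged. By It\^o's formula, $\Phi$ is a bounded martingale. It starts at $(2-\lambda)w^\lambda$. It ends at $0$ if $x=y=0$, and in $[W^\lambda,(2-\lambda)W^\lambda]$ if $r=W$. Optional stopping completes the proof.
\end{proof}

Perturbing both paths by at most $\kappa$ changes the left sides of \eqref{pair} by at most $2\kappa$, which is absorbed by a change of $w$. Only times before the paths leave $[-2\Gamma',2\Gamma']$ matter, and these are less than $n$ except with negligible probability. So (W) gives the following. If the $k$-pieces on both sides of $I_0$ are independent and $w\le20\kappa$, then
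\begin{equation}\label{grow}
\begin{aligned}
\P(\text{the growth reaches rise }\Gamma'/2)&\le C(\kappa/\Gamma')^\lambda,\\
\P(\text{the growth reaches rise }\Gamma')&\ge c(\kappa/\Gamma')^\lambda\qquad\text{if }w\ge10\kappa.
\end{aligned}
\end{equation}

\subsection{The upper bound}\label{s:up}

\begin{proposition}\label{upper}
Fix $\gamma>0$. Let $K$ be large and $|\rho-\rho_c|\le\Gamma_K^{-1-\gamma}$. Outside an event of probability $\Gamma_K^{-\lambda+o(1)}$, the origin is surrounded by a dual circuit in the box
\[[-e^{\Gamma_K},e^{\Gamma_K}]\times[-\Gamma_K^{2+\gamma},\Gamma_K^{2+\gamma}]\]
with probability at least $1-\Gamma_K^{-1}$, under every boundary condition.
\end{proposition}

\begin{proof}
Let $B_k$ be the event that the free dual measure on $[-e^{\Gamma_{k+1}},e^{\Gamma_{k+1}}]\times\CC_{k+1}$ gives probability less than $1-e^{-m_k/4}$ to a circuit around the origin. It is determined by $\CC_{k+1}$. We claim that, for $1\le k<K$,
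\begin{equation}\label{Bk}
\P(B_k\mid\CC_k)\le R_k^{-\lambda}\ln^2\Gamma_k\qquad\text{if }\CC_k\text{ is normal}.
\end{equation}
If $\CC_k$ is an up piece, let $I_0=\CC_k$. If it is a down piece, lower its height to $\Gamma$. This keeps the lifetime and toll of its dual valid, and we use only dual statements. In that case let $I_0$ be $\CC_k$ together with its two neighbours, which is an ascending chain.

Consider $n$ pieces on each side of $I_0$. Except with probability $\Gamma^{-1/3+o(1)}$, their heights and those of the neighbours are at most $\kappa$, no tie involves a piece outside $I_0$, and $\Er\le m/100$ for all subchains. This probability is much smaller than $R^{-\lambda}$. By \eqref{grow}, it remains to show that $B_k$ fails if the growth is blocked within these pieces at a chain $[c,d]$ of rise $r<\Gamma'/2$.

Let $a<c$ be the nearest vertex with $f_a>f_d$, and $b>d$ the nearest with $f_b<f_c$. The chain $[a,b]$ is descending and its largest rise is $r$. As there is no tie, $f$ falls by at least $r+m$ along each of $[a,c]$ and $[d,b]$. Put $t=e^{r+m/2}$. By Lemma \ref{glue}(a), each of these two chains has a dual horizontal crossing over $[-t,t]$, except with probability $2e^{-m/2+\Er}$. By \eqref{vert}, $[a,b]$ has dual vertical crossings in $(0,t]$ and in $[-t,0)$, except with a still smaller probability. The four crossings surround the origin.

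With the original heights, $[a,b]$ is still descending, and its oscillation is less than $\Gamma'$. So it has no $\Gamma'$-extremum in its interior, and it lies in $\CC_{k+1}$. This proves \eqref{Bk}.

Let $k_0$ be the first index with $m_{k_0}\ge4\ln\Gamma_K$; then $\Gamma_{k_0}=\Gamma_K^{o(1)}$. Decompose according to the last $j\in[k_0,K)$, if any, for which $\CC_j$ is not normal. Since $\CC_k$ determines all earlier $\CC_j$ and $B_j$, \eqref{normal} and \eqref{Bk} give
\[\P\Big(\bigcap_{k_0\le k<K}B_k\Big)\le\Gamma_K^{o(1)}\bigg[\Big(\frac{\Gamma_{k_0}}{\Gamma_K}\Big)^\lambda+\sum_{j<K}\Gamma_j^{-1/2}\Big(\frac{\Gamma_{j+1}}{\Gamma_K}\Big)^\lambda\bigg].\]
This is $\Gamma_K^{-\lambda+o(1)}$, because $\lambda<1/2$. The height of the box is controlled by \eqref{normal}.
\end{proof}

\subsection{The lower bounds}\label{s:low}

\begin{proposition}\label{lower}
Fix $\gamma>0$ and let $\rho=\rho_c$. There is $c>0$ such that, for large $K$, the following both hold with probability at least $\Gamma_K^{-\lambda-o(1)}$.
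\begin{enumerate}
\item With $\phi^0$-probability at least $c$, the origin is connected to the column $x=e^{\Gamma_K}$ within the rows $|y|\le\Gamma_K^{2+\gamma}$.
\item $\phi^0((0,0)\leftrightarrow(x,0))\ge c$ for all $|x|\le e^{\Gamma_K}$.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{ladder} consists of nested strips $I_0\subset I_1\subset\cdots$, lengths $t_0\le t_1\le\cdots$, and the events $\H([-t_j,t_j],I_j)$ and $\V([0,t_j],I_{j+1})$. If these events hold, all the crossings are connected.

Call $\CC_k$ \emph{fit} if it is a normal up piece of height at least $2\Gamma_k$. Let $F_k$ be the event that $\CC_{k+1}$ is fit and that there is a ladder from $\CC_k$ to $\CC_{k+1}$ with
\[\Gamma_k+m_k/2\le\ln t_j\le\Gamma_{k+1}+m_k/2,\]
whose events fail with total probability at most $e^{-m_k/4}$ under the free measure on $\Z\times\CC_{k+1}$. This event is determined by $\CC_{k+1}$. We claim that, for $k\ge1$,
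\begin{equation}\label{Fk}
\P(F_k\mid\CC_k)\ge R_k^{-\lambda}\ln^{-4}\Gamma_k\qquad\text{if }\CC_k\text{ is fit}.
\end{equation}
Grow $I_0=\CC_k$ in three stages.

First, by (ii), the next trough lies at least $\Gamma/2$ above the bottom of $I_0$ with probability at least $1/4$. From there the profile climbs to $10\kappa$ above that bottom, without going below it, with probability at least $c\Gamma/\kappa$. This is optional stopping for the walk of troughs. Indeed, the exit time has mean at most $C\ln^6\Gamma$, so the drift contributes $o(\Gamma)$, and the overshoot exceeds $\kappa$ only with negligible probability.

Second, by \eqref{grow}, the growth then reaches rise $\Gamma'$ with probability at least $cR^{-\lambda}$.

Third, at that moment nothing has been revealed beyond the end that was last extended. By (W), with probability at least $c$ the profile continues on that side so as to add $2\Gamma'$ to the rise, with no move of $\Gamma'/2$ in the opposite direction.

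The resulting chain is ascending, with rise at least $3\Gamma'$ and largest fall less than $\Gamma'$. It is therefore contained in $\CC_{k+1}$, which is an up piece of height at least $2\Gamma'$.

Now remove the event that $\CC_{k+1}$ extends over more than $n$ pieces on either side, or has height above $\kappa_{k+1}$. Also remove the events that a tie involves one of these $2n$ pieces, or that their errors add up to more than $\Gamma^{1/2}$. The total probability removed is $\Gamma^{-1/3+o(1)}$. On what remains, $\Er\le m/100$ for all subchains. The error of $\CC_{k+1}$ is at most $C\Gamma^{1/2}\le\Gamma'^{1/2}$, so $\CC_{k+1}$ is fit.

Let $I_0,I_1,\dots$ be the chains of the growth, followed by the chain from the third stage and by $\CC_{k+1}$. Since there is no tie, the largest fall $D_{j+1}$ in $I_{j+1}$ is at most the rise of $I_j$ minus $m$. Take $\ln t_j=\max(D_{j+1},\Gamma)+m/2$. By Lemma \ref{glue}(a) and \eqref{vert}, each event of the ladder fails with probability at most $2e^{-m/2+\Er}$. There are at most $Cn$ of them. This proves \eqref{Fk}.

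With positive probability, $\CC_1$ is fit and has length at most some constant. By \eqref{Fk}, this event and $F_1,\dots,F_{K-1}$ all hold with probability at least $\Gamma_K^{-\lambda-o(1)}$. By \eqref{normal}, we may also assume that $\ell(\CC_K)\le\Gamma_K^{2+\gamma}$. The ladders concatenate. Add the event $\H([-t,t],\CC_K)$ with $t=e^{3\Gamma_K/2}$, which is likely because $\CC_K$ is fit. All the events then hold with probability at least $1/2$. Opening the vertical segment through the origin in $\CC_1$ attaches the origin, at a constant cost by FKG. This gives the first statement. The translate of the construction by $x$ meets the same last horizontal crossing, so FKG gives the second.
\end{proof}

Beyond the critical window, the drift supplies a ladder with high probability.

\begin{proposition}\label{super}
Fix $\gamma\in(0,1/100)$, and put $t_n=\exp(n^{1/2-\gamma/2})$. Let $n$ be large and $\rho\ge\rho_c+n^{-1/2+\gamma}$. Let $I$ be a strip of between $n$ and $10n$ rows, and let $I^+$ be $I$ with $n/10$ rows added on each side. With probability at least $1-n^{-\gamma}$, the free measure on $\Z\times I^+$ gives probability at least $1-1/n$ to each of $\V([0,t_n],I)$ and $\H([-t_n,t_n],I)$.
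\end{proposition}

\begin{proof}
By monotonicity, take $\rho=\rho_c+n^{-1/2+\gamma}$. Choose $k$ with $\Gamma_k=n^{1/2-2\gamma+o(1)}$. Proposition \ref{crit} applies, and gives $\bar\ell_k=n^{1-4\gamma+o(1)}$ and $\E X=\Gamma_kn^{-\gamma+o(1)}$.

Consider the $k$-pieces after the one that contains the lowest row of $I^+$. Except with probability $n^{-2\gamma+o(1)}$, the following hold throughout $I^+$.
\begin{itemize}
\item The omitted piece has length at most $n^{1-\gamma}$, by \eqref{normal}. The first $j$ pairs have total length within $n^{1-\gamma}$ of $j\bar\ell_k$, by Kolmogorov's inequality. So there are $n^{4\gamma+o(1)}$ pieces.
\item The profile rises by at least $n^{1/2}$ over any $n/100$ rows, and its largest fall is at most $n^{1/2-3\gamma/4}$. This is Bernstein's inequality: the mean rise is $n^{1/2+\gamma+o(1)}$, and $\Gamma_k^2/\E X=n^{1/2-\gamma+o(1)}$.
\item All errors are at most $\Gamma_k^{1/2}$, so that $\Er\le n^{1/3}$.
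\end{itemize}
The chain from the lowest to the highest vertex in $I^+$ is then ascending and contains $I$. Apply \eqref{vert} to it, and Lemma \ref{glue}(a) to a maximal chain inside $I$ that begins and ends with up pieces.
\end{proof}

\subsection{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s:end}

For $n\ge1$ let $\mathsf S_n$ be the event that, for every $n'=2^jn$ with $j\ge0$, there are
\begin{itemize}
\item a horizontal crossing of $[-t_{n'},t_{n'}]\times[-2n',-n']$, and
\item a vertical crossing of $[0,t_{n'}]\times[-4n',-n']$.
\end{itemize}
These crossings form a connected set that reaches the infinite past. Their probabilities are estimated in Proposition \ref{super} using negative rows only.

\begin{proof}[Proof of Theorem \ref{t1}]
At $\rho=\rho_c$, Proposition \ref{upper} holds for all large $K$, so $\E[\A]=0$. Monotonicity gives the same for $\rho<\rho_c$.

Let $\rho>\rho_c$. By Proposition \ref{super} and the Borel--Cantelli lemma, almost surely there is $n$ such that $\mathsf S_n$ has probability at least $1/2$ under the free measure on the negative rows. Opening a vertical segment attaches the origin, with positive probability. Hence $\I>0$. The limit of $\rho_c$ was found in Proposition \ref{crit}.
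\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Fix a small $\gamma>0$, which will tend to $0$ at the end. Recall that $\Gamma_{K+1}=\Gamma_K^{1+o(1)}$.

\emph{Upper bounds.} Apply Proposition \ref{upper} with the largest $K$ such that, respectively,
\[\rho-\rho_c\le\Gamma_K^{-1-\gamma},\qquad\Gamma_K^{2+\gamma}<n,\qquad e^{\Gamma_K}<x.\]
The dual circuit separates the origin from the wired row, and from $(x,0)$. This gives the three upper bounds.

\emph{Lower bound for $\D(x)$.} This is the second statement of Proposition \ref{lower}, with the smallest $K$ such that $e^{\Gamma_K}\ge x$.

For the other two bounds, let $G_K$ be the event in the first statement of Proposition \ref{lower}. It is increasing in the variables $1-\beta_y$. So $\P(G_K)\ge\Gamma_K^{-\lambda-o(1)}$ for all $\rho\ge\rho_c$.

\emph{Lower bound for $\A$.} Take the smallest $K$ with $\Gamma_K^{-1+2\gamma}\le\rho-\rho_c$, and put $n=\Gamma_K^{2+\gamma}$. Then $\rho\ge\rho_c+n^{-1/2+\gamma}$ and $t_n\le e^{\Gamma_K}$. Let $G'$ be the event that $\phi^0$ gives probability at least $1/2$ to the intersection of $\mathsf S_n$ with a vertical crossing of $[0,t_n]\times[-2n,n]$. This event is increasing, and $\P(G')\ge1/2$ by Proposition \ref{super}. The extra crossing meets both the path in $G_K$ and the first horizontal crossing in $\mathsf S_n$. By FKG, $\A\ge c$ on $G_K\cap G'$. By the Harris inequality for the environment,
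\[\E[\A]\ge c\,\P(G_K)\ge(\rho-\rho_c)^{\lambda/(1-2\gamma)+o(1)}.\]

\emph{Lower bound for $\A_n$.} Let $\rho=\rho_c$, and take the smallest $K$ with $\Gamma_K^{2-\gamma}\ge n$. By (i), (v) and \eqref{normal}, with probability tending to one $\CC_{K-1}$ is normal and contains the rows $|y|\le n$. Whether it is an up or a down piece, it then has depth at most $2\kappa_{K-1}$, which is much smaller than $\Gamma_K$. So the increasing event
\[G''=\big\{\phi^0\big(\text{vertical crossing of }[0,e^{\Gamma_K}]\times[-n,n]\big)\ge1/2\big\}\]
has probability at least $1/2$. The path in $G_K$ either leaves the rows $|y|\le n$ or meets this crossing. Hence on $G_K\cap G''$ the origin is connected to row $n$ or row $-n$ with $\phi^0$-probability at least $c$. The law of the environment is invariant under $y\mapsto-y$, and $\A_n\ge\phi^0(0\leftrightarrow\text{row }{-n})$. Using the Harris inequality again,
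\[\E[\A_n]\ge c\,\P(G_K)\ge n^{-\lambda/(2-\gamma)-o(1)}.\]
Letting $\gamma\to0$ completes the proof.
\end{proof}

\end{document}
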